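\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\fK}{\widetilde{\mathcal{K}}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\fD}{\widetilde{\mathcal{D}}}
\newcommand{\bD}{\overline{\mathcal{D}}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\G}{\mathsf{G}}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\Emb}{\mathrm{Emb}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\sd}{\mathrm{sd}}
\DeclareMathOperator*{\hocolim}{hocolim}
\DeclareMathOperator*{\holim}{holim}

\title[Graph cocycles and the long knot space]
{Graph cocycles give the whole cohomology of the long knot space, except in dimension three}
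\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for every $n\ge 4$ the configuration space integral is a quasi-isomorphism from the
graph complex of Cattaneo, Cotta-Ramusino and Longoni to the de Rham complex of the space of long
knots in $\R^n$. For $n=3$ even injectivity fails: after the anomaly is corrected, a non-zero graph
cohomology class of order six yields an exact $4$-form.
\end{abstract}

\maketitle

\section{Introduction}

The cohomology of the space $\K_n$ of long knots in $\R^n$ has been approached from two sides.
One is embedding calculus. For $n\ge4$, D.~Sinha \cite{Sinha} derived from it a spectral sequence
converging to $H^*(\K_n)$, and P.~Lambrechts, V.~Turchin and I.~Voli\'c \cite{LTV} proved that this
sequence collapses rationally.

The other is integration. Extending the work of R.~Bott and C.~Taubes \cite{BT} and of M.~Kontsevich
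\cite{Kon94}, A.~Cattaneo, P.~Cotta-Ramusino and R.~Longoni \cite{CCL} defined for $n\ge 4$ a
cochain map
\[
 I:\D=\bigoplus_{k,l}\D^{k,l}\longrightarrow\Omega^*(\K_n)
\]
on a complex of graphs, bigraded by the \emph{order} $k$ and the \emph{defect} $l$. They showed that
$I$ is injective on the cohomology of defect zero, that is, on trivalent cocycles. K.~Sakai
\cite{Sakai08} proved that for odd $n$ the generator of $H^{3,1}(\D)$ also gives a non-zero class.
Examples for even $n$ are studied in \cite{Longoni,Pelatt}. These proofs evaluate the integral on a
specially constructed cycle. By \cite{LTV} the source and the target of $I$ have abstractly
isomorphic cohomology, and $I$ has been conjectured to induce an isomorphism
\cite[Conjecture 4.8]{Volic13}.

In this paper we prove the conjecture.

\begin{thm}[see \S\ref{sec:integral} for the notation]\label{main}
For every $n\ge4$, of either parity, $I$ is a quasi-isomorphism:
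\[
 I:\bigoplus_{(n-3)k+l=d}H^{k,l}(\D)\xrightarrow{\ \cong\ }H^d_{DR}(\K_n)\qquad(d\ge0).
\]
\end{thm}

Since $I$ is multiplicative for the shuffle product of graphs \cite{CCL05}, we obtain the following.

\begin{cor}
For $n\ge4$ the algebra $\D$ is, via $I$, a real model of $\K_n$.\qed
\end{cor}

When $n=3$, the anomalous faces deform the differential $\delta$ of $\D$ to a differential
$\partial$, where $\partial-\delta$ lowers the order, and $I$ is a cochain map for $\partial$.
Surjectivity is out of the question, as $H^0(\K_3)$ has uncountable dimension. Injectivity is the
natural thing to hope for. It holds in degree zero by the theory of finite type invariants, and
non-zero finite type classes of degree one are found in \cite{Sakai11,KS,Mortier,Zhang}. S.~Moriya
\cite{Moriya} points out that the non-triviality of the classes of positive degree is unknown in
general. We show that injectivity fails.

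\begin{thm}\label{three}
Let $n=3$. Then $H^{6,4}(\D)\ne0$. Every $\delta$-cocycle $\Gamma\in\D^{6,4}$ can be completed by
graphs of lower order to a $\partial$-cocycle $\widehat\Gamma$, and $\widehat\Gamma$ is not a
$\partial$-coboundary if $[\Gamma]\ne0$. For every such completion the closed form
$I(\widehat\Gamma)\in\Omega^4(\K_3)$ is exact.
\end{thm}

Thus a graph cocycle which is non-trivial on $\K_5,\K_7,\dots$ can be trivial on $\K_3$.
Theorem \ref{three} uses published computer calculations of graph cohomology, which are stated in
\S\ref{nontrivalent}. Theorem \ref{main} uses none.

The proof of Theorem \ref{main} constructs no cycles. We allow some vertices of a graph to be pinned
at fixed points of the line. This extends $I$ naturally to knots with holes, where it reduces to
Kontsevich's graph model of configuration spaces \cite{Kon99,LV}. The theorem of T.~Goodwillie and
J.~Klein \cite{GK} then lets us fill the holes. The idea of combining the integrals with embedding
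calculus is due to Voli\'c \cite{Volic06}, and an analogue of Theorem \ref{main} for braids is proved
in \cite{KKV}. Theorem \ref{three} combines the same extension of $I$ with the description of $\K_3$
by A.~Hatcher and R.~Budney \cite{Budney10}.

The second section treats knots with holes, and the operations which produce all the cycles of
$\K_3$. The third section constructs the integrals and proves Theorem \ref{main}. Readers interested
only in that theorem need only \S\ref{holes} and \S\S\ref{complex}--\ref{filling}. In the last
section we evaluate the integrals on the cycles of $\K_3$ and prove Theorem \ref{three}.

\section{The space of long knots and its operations}

Chains and (co)homology have real coefficients.

\subsection{Knots with holes}\label{holes}

\begin{definition}
A \emph{system of $r$ holes} is a family $J_1,\dots,J_r$ of non-empty finite unions of open
intervals, the closures of all these intervals being pairwise disjoint and contained in $(-1,1)$. It
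is \emph{simple} if each $J_s$ is one interval. For $S\subset\{1,\dots,r\}$ put
$A_S=\R\setminus\bigcup_{s\in S}J_s$.

For $A=A_S$, let $E(A)$ be the space of smooth embeddings $f:A\to\R^n$ with $f(t)=(0,\dots,0,t)$ for
$|t|\ge1$. In particular $\K_n=E(\R)$.\qed
\end{definition}

These spaces are open in affine spaces modelled on separable nuclear Fr\'echet spaces, so de Rham's
theorem holds for them \cite{KM}. Suppose $A\ne\R$, and let $x_1,\dots,x_b$ be the left endpoints of
its bounded components. Shrinking the components shows that the values and the unit tangent vectors
at the $x_i$ give a weak equivalence
\begin{equation}\label{conf}
 E(A)\simeq\Conf(\R^n,b)\times(S^{n-1})^b .
\end{equation}

Restriction makes $S\mapsto E(A_S)$ a cubical diagram. Homotopy limits and colimits of complexes over
the non-empty sets $S$ are the usual total complexes. The next lemma is a standard consequence of
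embedding calculus (compare \cite{Sinha,Weiss}).

\begin{lem}\label{convergence}
Let $n\ge4$. For a simple system of $r$ holes, the map
\[
 \hocolim_{S\ne\emptyset}\Omega^*(E(A_S))\longrightarrow\Omega^*(\K_n)
\]
induces an isomorphism on $H^j$ for $j\le r/2-1$.
\end{lem}

\begin{proof}
The Goodwillie--Klein theorem \cite{GK} says that a face of dimension $m\ge2$ of the cube $E(A_S)$ is
$(m-1)(n-3)$-cartesian. An edge of the cube is a fibration whose fibers are spaces of arcs in the
complement of a $1$-manifold. These are non-empty and connected by general position. So every face of
dimension $m\ge1$ is $\kappa(m)$-cartesian, where $\kappa(m)=\max(1,m-1)\ge m/2$.

By the dual Blakers--Massey theorem \cite[Theorem 2.6]{Goodwillie}, such a cube is $N$-cocartesian,
where $N$ is the minimum of $r-1+\sum\kappa(m_\alpha)$ over all partitions $r=\sum m_\alpha$. Hence
$N\ge r-1+r/2$. The $j$-th cohomology of the cone of our map is the $(j+r)$-th reduced cohomology of
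the total cofiber of the cube, so it vanishes for $j\le r/2-1$.
\end{proof}

\subsection{Framed knots in dimension three}\label{framed}

For the rest of this section $n=3$. We use three models of framed knots with holes. Let
$S^1=\R/4\Z$, let $V=D^2\times S^1$ be an unknotted solid torus in $S^3$, and put
$Z=D^2\times[-1,1]\subset V$. For $A=A_S$ let $\bar A\subset S^1$ be the complement of the same
holes.
\begin{itemize}
\item $\widetilde E(A)$ is the space of $f\in E(A)$ with a unit normal vector field which is standard
for $|t|\ge1$.
\item $X(A)$ is the space of orientation preserving embeddings $D^2\times A\to D^2\times\R$ which are
the identity for $|t|\ge1$, as in \cite{Budney07}.
\item $Y(A)$ is the space of orientation preserving embeddings $D^2\times\bar A\to S^3$.
\end{itemize}
Passing to the core, and closing up by the identity, give weak equivalences
\begin{equation}\label{models}
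 \widetilde E(A)\longleftarrow X(A)\longrightarrow Y(A)/SO(4)
\end{equation}
which are natural in $A$. For the second, note that $Y(A)$ fibers over the space of embeddings of
$D^2\times(S^1\setminus(-1,1))$, which is equivalent to $SO(4)$. We write $X=X(\R)$ and $Y=Y(\R)$,
and denote any of the three models for $A=\R$ by $\fK$. Then $\fK\simeq\K_3\times\Z$. For $A\neq\R$,
\eqref{conf} holds for $\widetilde E(A)$ with $SO(3)$ in place of $S^2$.

There are two kinds of operations on $H_*(\fK)$.

\subsubsection{Rotations}
The torus $SO(2)\times S^1$ acts on $V$, hence on $Y/SO(4)$. Its two circles give operators
\[
 \Delta_\mu,\ \Delta_\lambda:H_l(\fK)\longrightarrow H_{l+1}(\fK),\qquad \Delta_\lambda^2=0 .
\]
On $H_0$ they produce the Gramain and the Fox--Hatcher cycles.

\subsubsection{Splicing}
Fix $P\in Y$ and orientation preserving embeddings $\phi_1,\dots,\phi_m:Z\to S^3$ with disjoint
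images. Suppose that each $P^{-1}(\phi_i(Z))$ is a non-empty finite union of cylinders
$D^2\times[a,b]$ with $[a,b]\subset(-1,1)$. Suppose also that on each of them $\phi_i^{-1}P$ is the
product of an embedding $D^2\to\operatorname{Int}D^2$ and a diffeomorphism $[a,b]\to[-1,1]$. The
\emph{splicing map}
\[
 \sigma:X^m\longrightarrow Y\longrightarrow\fK
\]
sends $(g_1,\dots,g_m)$ to the knot which equals $\phi_ig_i\phi_i^{-1}P$ on $P^{-1}(\phi_i(Z))$ and
$P$ elsewhere. Fixing all the $g_i$ but one gives a splicing map with $m=1$.

\subsection{All the cycles}

The \emph{complexity} of a component of $\fK$ is the number of pieces in the JSJ-decomposition of the
exterior of its knots.

\begin{lem}\label{generation}
Every homology class of positive degree in a component of $\fK$ is a linear combination of classes
\[
 \Delta_\mu y,\qquad\Delta_\lambda y,\qquad\sigma_*(z_1\times\dots\times z_m),
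\]
where the $z_i$ are homogeneous classes in components of smaller complexity.
\end{lem}

\begin{proof}
Let $N$ be the knot exterior, and put $\M(N)=\pi_0\Diff(N\text{ rel }\partial N)$. By theorems of
Hatcher (see \cite[\S2]{Budney10}), the component is a $K(\M(N),1)$, and it is contractible for the
unknot. The rotations correspond to the central subgroup of twists along a torus parallel to
$\partial N$.

Assume the knot is non-trivial. Let $W$ be the JSJ-piece containing $\partial N$, and let
$N_1,\dots,N_m$ be the components of $\overline{N\setminus W}$. They are exteriors of non-trivial
knots $g_i$, and our knot is isotopic to a splice $\sigma(g_1,\dots,g_m)$ \cite{Budney06}. A loop in
$X$ is covered by an isotopy of $Z$ relative to the boundary. Therefore $\sigma$ induces on
fundamental groups the extension by the identity, $\prod\M(N_i)\to\M(N)$.

By \cite[\S\S2--3]{Budney10}, $\M(N)$ contains $\Pi\times\prod\M(N_i)$ as a subgroup of finite index,
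where $\Pi$ is as follows.
\begin{itemize}
\item For a torus knot or a cable, $\Pi=\Z$ is generated by the meridional boundary twist.
\item If $W$ is hyperbolic, $\Pi=\Z^2$ is the group of boundary twists.
\item For a sum of $m\ge2$ prime knots, $W=Q\times S^1$ with $Q$ a disk with $m$ holes, and
$\Pi\subset\pi_0\Diff(Q\text{ rel }\partial Q)$ is the pure braid group.
\end{itemize}
The inclusion of a subgroup of finite index is surjective on real homology. This settles the first
two cases.

In the third case, $H_*(\pi_0\Diff(Q\text{ rel }\partial Q))$ is the $m$-th term of the homology of
the framed little disks operad. That operad is generated by the product and the rotation
\cite{Getzler}. So this homology is spanned by the tori generated by Dehn twists along disjoint
curves $\gamma$ in $Q$. Consider the product of such a torus with classes of the groups $\M(N_i)$. If
some $\gamma$ is parallel to the outer boundary, the product lies in the span of the images of
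$\Delta_\mu$ and $\Delta_\lambda$. Otherwise take the outermost curves, together with the inner
boundary circles which they do not enclose. Their products with $S^1$ cut off at least two disjoint
exteriors of partial connected sums, each of smaller complexity. Our class is then the image of a
cross product under the connected sum of these knots, which is a splicing map.
\end{proof}

\subsection{A filtration of the cycles}

\begin{definition}
Let $F^r\subset H_*(\fK)$ be spanned by the classes which, for some system of $r$ holes, lift to the
total homotopy fiber of the cube of complexes $C_*(X(A_S))$. Equivalently, such a class vanishes in
$\holim_{S\ne\emptyset}C_*(X(A_S))$. We put $F^0=H_*(\fK)$.\qed
\end{definition}

Forgetting a hole shows that $F^{r+1}\subset F^r$. Any of the models \eqref{models} may be used in
the definition.

\begin{lem}\label{operations}
\begin{enumerate}
\item $\sigma_*(F^{r_1}\times\dots\times F^{r_m})\subset F^{r_1+\dots+r_m}$.
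\item $\Delta_\mu F^r\subset F^r$, and $\Delta_\lambda F^r\subset F^{r-1}$ for $r\ge1$.
\item For a splicing map $\sigma$ with $m=1$ there is an integer $w$ such that
$(\Delta_\lambda\sigma_*-w\,\sigma_*\Delta_\lambda)F^r\subset F^r$ for all $r\ge1$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Take a system of $r_i$ holes for the $i$-th variable. For each of its holes $J$, the set
$P^{-1}\phi_i(D^2\times J)$ has the form $D^2\times J'$. The sets $J'$ form a system of $\sum r_i$
holes. The formula for $\sigma$ defines a map from the product of the $m$ cubes to the cube of this
system, and the cross product of lifts gives a lift.

(2) The group $SO(2)$ acts on the whole cube $Y(A_S)/SO(4)$, which proves the first claim.

For the second let $r\ge2$ and $p=r-1$. Consider the topologically enriched presheaf
$\mathcal C(U)=C_*(\Emb(D^2\times U,S^3))$ on $1$-manifolds, regarded as a simplicial vector space.
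Manifold calculus \cite{BW} provides a map of enriched presheaves $\mathcal C\to T_p\mathcal C$ with
two properties. It is an equivalence on unions of at most $p$ open intervals. Moreover
$T_p\mathcal C$ takes the cube obtained by deleting $p+1$ disjoint closed sets to a homotopy
cartesian cube. We may delete closed holes instead of open ones. We may also ignore the embeddings
which do not preserve the orientation, because they span a direct summand of each cube.

Let $z\in H_*(X)$ lift to the total fiber for some system of $r$ holes, and let $z'\in H_*(Y)$ be its
image. By the second property $z'$ vanishes in $T_p\mathcal C(S^1)$. The map
$\mathcal C(S^1)\to T_p\mathcal C(S^1)$ is equivariant for the rotations of $S^1$, so
$\Delta_\lambda z'$ vanishes there too. Now take a simple system of $p$ holes. For $S\ne\emptyset$ the
set $\bar A_S$ consists of at most $p$ intervals. By the first property $\Delta_\lambda z'$ vanishes
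in $\holim_{S\ne\emptyset}C_*(Y(A_S))$. Dividing by $SO(4)$ gives $\Delta_\lambda z\in F^{p}$.

(3) The solid torus $\overline{S^3\setminus V}$ is a collar on the annulus
$\partial D^2\times[-1,1]$. Hence after an isotopy we may assume that $\phi_1$ is the inclusion and
$P(V)\subset\operatorname{Int}V$. Then $\sigma$ is induced by the map $h\mapsto h\circ P$ of $Y$.
Conversely, every orientation preserving embedding $P:V\to\operatorname{Int}V$ is isotopic in $V$ to
one which defines a splicing map. We write $\sigma_P$ for the induced map on homology. It depends
only on the isotopy class of $P$. Let $w$ be the winding number of $P$.

Suppose $P'$ is obtained from $P$ by a crossing change or a change of framing. After an isotopy both
define splicing maps, and they agree outside $D^2\times J_0$, for an interval $J_0\subset(-1,1)$ such
that both send $D^2\times\overline{J_0}$ into $V\setminus Z$. The two maps of cubes in (1) become
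equal when the additional hole $J_0$ is made. So their difference lifts to the total fiber for the
enlarged system, and
\begin{equation}\label{crossing}
 (\sigma_P-\sigma_{P'})F^r\subset F^{r+1}.
\end{equation}
Hence \eqref{crossing} holds for any $P'$ with winding number $w$.

Let $S^1$ act on $V$ by turning once around the meridian and $w$ times along the longitude. Choose
for $P'$ an equivariant tubular neighborhood of a free interior orbit, where $S^1$ acts on the source
$D^2\times S^1$ through the second factor. Equivariance gives
$\Delta_\lambda\sigma_{P'}=\sigma_{P'}(\Delta_\mu+w\Delta_\lambda)$. With $R=\sigma_P-\sigma_{P'}$ we
get
\[
 \Delta_\lambda\sigma_P-w\,\sigma_P\Delta_\lambda
 =\sigma_{P'}\Delta_\mu+\Delta_\lambda R-wR\Delta_\lambda .
\]
Each term on the right preserves $F^r$, by (1), (2) and \eqref{crossing}.
\end{proof}

\section{Configuration space integral}\label{sec:integral}

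In this section $n\ge3$.

\subsection{Graph complex}\label{complex}

\begin{definition}[\cite{CCL,Sakai08}]
A \emph{graph} has $p\ge0$ \emph{interval vertices}, ordered along a line, $q\ge0$ \emph{free
vertices}, and $e$ edges. Each interval vertex meets an edge. Each free vertex has valence at least
three and is joined by a path to an interval vertex. Loops occur only at interval vertices. A graph
with a double edge, or with two loops at one vertex, is zero. The \emph{order} and the \emph{defect}
are
\[
 k=e-q,\qquad l=2e-3q-p\ \ge0 .
\]
Vertices and edges are labeled and edges are directed. A change of these choices multiplies the graph
by the same sign as the integral defined below. The graphs of order $k$ and defect $l$ span
$\D^{k,l}$, which has total degree $(n-3)k+l$.

The differential $\delta:\D^{k,l}\to\D^{k,l+1}$ is the signed sum of the contractions of the edges
with a free endpoint and of the arcs between consecutive interval vertices.\qed
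\end{definition}

The signs are those of the boundary orientation in Stokes' formula. The bigraded complex depends only
on the parity of $n$, and $H^{k,l}$ always refers to $\delta$. Note that
\begin{equation}\label{count}
 2k=l+p+q .
\end{equation}

We need two extensions of this definition.

\subsubsection{Decorations}
Let $\theta$ be the invariant unit volume form of $S^{n-1}$, and put $\Lambda=\R\oplus\R\theta$. We
regard a loop as the decoration of its vertex by $\theta$; the other interval vertices are decorated
by $1$. When vertices merge, their decorations are multiplied.

For $n=3$ let $\eta$ be the invariant connection form of $SO(3)\to S^2$, scaled so that
$d\eta=\theta$. The inclusion $\widetilde\Lambda=\Lambda\oplus\Lambda\eta\subset\Omega^*(SO(3))$ is a
quasi-isomorphism, with cohomology spanned by $1$ and $\eta\theta$. Using $\widetilde\Lambda$ in
place of $\Lambda$ we get a complex $\fD\supset\D$, in which $\delta$ includes $d\eta=\theta$. A
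factor $\eta$ is called a \emph{dot}. It adds one to $k$ and one to $l$, and a dotted vertex need not
meet an edge. Everything in \S\S\ref{complex}--\ref{integrals}, as well as Lemma \ref{local} and
\eqref{MV}, applies equally to $\fD$ and $\widetilde E(A)$.

\subsubsection{Pinned vertices}
Fix a system of holes. The endpoints of all its intervals are the \emph{cut points}. A \emph{graph
on} $A=A_S$ has one \emph{pinned} interval vertex at each cut point. Its other interval vertices are
\emph{moving}: each is assigned, compatibly with the order, to a component of
$A\setminus\{\text{cut points}\}$. The conditions are as before, except that a pinned vertex may be
\emph{vacant}, that is, have no edge and decoration $1$. These graphs span $\D(A)$. The total degree
is computed as before, with $p$ counting only the moving vertices.

All the $A_S$ have the same cut points, so $\D(A_{S'})\subset\D(A_S)$ for $S\subset S'$. We
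distinguish $\D(A_\emptyset)$ from $\D$, which has no cut points.

\subsection{The integrals}\label{integrals}

Let $\Gamma$ be a graph on $A$ and $f\in E(A)$. Consider the configurations of the vertices of
$\Gamma$ in $\R^n$ in which a pinned vertex at $c$ lies at $f(c)$, and the moving vertices lie on $f$,
in order, with parameters in their assigned components. An edge gives the pull-back of $\theta$ by
the Gauss map of its endpoints. A decoration is pulled back by the unit tangent vector, or by the
frame, at its vertex. Integrating the product of these forms over the configurations gives
$I(\Gamma)\in\Omega^*(E(A))$. The map
\[
 I:\D(A)\longrightarrow\Omega^*(E(A))
\]
is strictly natural in $A$. Without cut points it is the map of \cite{CCL}.

If all the interval vertices move freely, the configurations have the Bott--Taubes compactification,
a manifold with corners to which the forms extend (\cite{BT}; see \cite{KMV} for long knots). Record
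the parameters of the vertices which are to be pinned. Over distinct finite values this map is a
submersion on every stratum, since these vertices then lie in different clusters. So its fiber is a
compact manifold with corners, and it compactifies our domain of integration. A face of codimension
one is of one of two kinds.
\begin{itemize}
\item A set $B$ of at least two vertices collides. The interval vertices of $B$ are consecutive, and
at most one is pinned.
\item A non-empty set $B$ of vertices, none of them pinned, escapes to infinity.
\end{itemize}

For a collision let $\Gamma_B$ consist of $B$ and the edges between distinct vertices of $B$. Let
$\widehat C_B$ be the compactified space of configurations of $B$ modulo translation and scaling,
with the interval vertices in order on a line of direction $u$. It fibers over $S^{n-1}\ni u$, or
over a point if $B$ has no interval vertex. Let $a_B$ be the fiber integral of the edge forms of
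$\Gamma_B$. By rotation invariance $a_B\in\Lambda$. It does not matter for $a_B$ whether a vertex is
pinned.

If $|B|=2$ and $B$ contains a free vertex, then $a_B=\pm1$ when $\Gamma_B$ has an edge, and $a_B=0$
otherwise. For two interval vertices, $a_B=\pm\theta$ when $\Gamma_B$ has an edge, and $a_B=\pm1$
otherwise. The arguments in the next lemma go back to \cite{Kon94,BT,CCL}.

\begin{lem}\label{faces}
The faces at infinity do not contribute to Stokes' formula. If $|B|\ge3$ and $a_B\ne0$, then $n=3$,
the form $a_B$ is a multiple of $\theta$, and $\Gamma_B$ is connected, has order at least two and has
at least two interval vertices.
\end{lem}

\begin{proof}
Let $B$ have $p$ interval and $q$ free vertices.

Suppose $B$ escapes to infinity. The decorations other than $1$ vanish there, so we may assume that
$B$ has none. Let $e$ edges meet $B$; then $2e\ge3q+p$. Their forms are pulled back from a factor of
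the face of dimension $nq+p-1$. Their product has degree $(n-1)e\ge(n-3)q+3q+p$, so it vanishes.

Now let $B$ collide, with $|B|\ge3$. If $\Gamma_B$ is disconnected, translate one component, along
$u$ when $p>0$. If $\Gamma_B$ has a univalent free vertex, move it along its edge. In both cases we
get a non-zero direction in the fiber along which all the Gauss maps are constant, so $a_B=0$. If a
free vertex $x$ is bivalent in $\Gamma_B$ with neighbors $y$ and $z$, use the involution
$x\mapsto y+z-x$. It changes the orientation by $(-1)^n$ and the integrand by $(-1)^{n-1}$, so again
$a_B=0$.

In the remaining case $\Gamma_B$ is a connected graph with defect $l\ge0$, and its order satisfies
$k\ge2$ by \eqref{count}. If $p=0$, then $a_B$ is a form of degree $(n-3)k+l+n+1>0$ on a point. If
$p>0$, it is a form of degree $(n-3)k+l+2$ on $S^{n-1}$, and this exceeds $n-1$ unless $n=3$ and
$l=0$. If $p=1$, the integral does not involve $u$, so it has no component of positive degree.
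\end{proof}

Define
\[
 \partial\Gamma=d\Gamma+\sum_B\pm\,a_B\cdot\Gamma/B .
\]
Here $d$ differentiates the decorations, $B$ runs over the collisions, and $a_B$ multiplies the
decoration of the collapsed vertex. That vertex is pinned if $B$ contains a pinned vertex. On $\D$
and $\fD$ the term $d$ and the terms with $|B|=2$ make up $\delta$. By Lemma \ref{faces},
$\partial=\delta$ for $n\ge4$. For $n=3$, each term of $\partial-\delta$ creates a loop and lowers
both the order and the number of interval vertices.

\begin{prop}\label{cochain}
We have $\partial^2=0$ and $dI=I\partial$.
\end{prop}

\begin{proof}
The interior of the face of a collision $B$ fibers over the configurations of $\Gamma/B$. This bundle
is pulled back from $\widehat C_B$, and the forms outside $\Gamma_B$ come from the base. So the face
contributes $\pm I(a_B\cdot\Gamma/B)$, and Stokes' formula gives $dI=I\partial$.

Since the $a_B$ are closed, $d$ anticommutes with the collision terms. In the square of the latter,
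two disjoint collisions occur in both orders with opposite boundary orientations, and cancel. The
other terms come from pairs $B\subsetneq B'$. For fixed $B'$ they give $\Gamma/B'$ with the
coefficient $\sum_B\pm a_Ba_{B'/B}$. This is the integral of the edge forms of $\Gamma_{B'}$ over the
fiberwise boundary of $\widehat C_{B'}$, so it equals $\pm da_{B'}=0$. Discarding a graph $\Gamma/B$
with a double edge does not affect the sum: either the double edge lies within $B'/B$ and
$a_{B'/B}=0$, or it persists in $\Gamma/B'$.
\end{proof}

\subsection{Filling the holes}\label{filling}

Let $\G(b)$ be Kontsevich's complex of graphs with $b$ pinned, possibly vacant, vertices, no moving
vertices and no loops. Its differential contracts the edges with a free endpoint.

\begin{thm}[\cite{Kon99}, {\cite[Chapter 8]{LV}}]\label{KLV}
The cohomology of $\G(b)$ is spanned by forests without free vertices. Sending each edge to the class
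of its Gauss form identifies it with $H^*(\Conf(\R^n,b))$.\qed
\end{thm}

For $r\le\infty$, a superscript ${<}r$ denotes the subcomplex spanned by the graphs with fewer than
$r$ non-vacant interval vertices. Let $\sd:\D\to\D(A_\emptyset)$ send a graph to the sum of all the
assignments of its interval vertices to the components of $\R\setminus\{\text{cut points}\}$, the
pinned vertices being vacant. In $\partial\,\sd\,\Gamma$, the terms in which a vertex reaches a cut
point cancel in pairs. Thus $\sd$ is a cochain map, and clearly $I\circ\sd=I$.

\begin{lem}\label{local}
With respect to $\partial$ the following hold.
\begin{enumerate}
\item $\sd:\D^{<r}\to\D(A_\emptyset)^{<r}$ is a quasi-isomorphism.
\item Let $A\ne\R$ have $b<r$ bounded components. Then both maps
\[
 \D(A)^{<r}\longrightarrow\D(A)\xrightarrow{\ I\ }\Omega^*(E(A))
\]
are quasi-isomorphisms.
\end{enumerate}
\end{lem}

\begin{proof}
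Filter by the number of non-vacant vertices, free ones included, plus the number of dots. The
filtration is increasing, exhaustive and bounded below. The only terms of $\partial$ which preserve
this number move a vertex onto a vacant cut point. So the associated graded complex of $\D(A)$ is a
direct sum, indexed by the non-zero graphs of $\D$. The summand of a graph with $p$ interval vertices
is, up to a shift, the cellular Borel--Moore chain complex of
\[
 O_p(A)=\{(t_1,\dots,t_p)\in A^p\mid t_1<\dots<t_p\},
\]
with the cells determined by the cut points.

For $A=\R$ this space is an open cell, and $\sd$ gives its fundamental class. This proves (1).

For $A\ne\R$, a component of $O_p(A)$ is a product of spaces $O_j(L)$, one for each component $L$ of
$A$. If $L$ is a closed ray and $j\ge1$, or if $L$ is a compact interval and $j\ge2$, then $O_j(L)$
is homeomorphic to a product with $[0,\infty)$. Its Borel--Moore homology is then zero. The remaining
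components of $O_p(A)$ have at most one point in each bounded component of $A$ and none in the rays.
Each is a compact cube, whose homology is carried by the corner where these points are at the left
endpoints $x_i$.

Let $\mathcal G$ be the subcomplex of graphs whose non-vacant interval vertices are all pinned at
some of $x_1,\dots,x_b$. We have shown that the inclusions of $\mathcal G$ in $\D(A)^{<r}$ and in
$\D(A)$ are quasi-isomorphisms. By Lemma \ref{faces}, $\mathcal G=\G(b)\otimes\Lambda^{\otimes b}$ as
a complex. On its graphs without free vertices, $I$ involves no integration, and gives the products
of Gauss forms and decorations. Theorem \ref{KLV} and \eqref{conf} now show that $I|_{\mathcal G}$ is
a quasi-isomorphism.
\end{proof}

The complexes $\D(A_S)$ are spanned by subsets of one basis, and
$\D(A_S)=\bigcap_{s\in S}\D(A_{\{s\}})$ for $S\neq\emptyset$. Hence the Mayer--Vietoris map
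\begin{equation}\label{MV}
 \hocolim_{S\ne\emptyset}\D(A_S)\longrightarrow\Sigma:=\sum_{s=1}^r\D(A_{\{s\}})
 \subset\D(A_\emptyset)
\end{equation}
is a quasi-isomorphism. The same holds with the superscript ${<}r$.

\begin{proof}[Proof of Theorem \ref{main}]
Take a simple system of $r$ holes. By naturality we have a commutative square
\[
\begin{array}{ccc}
 \displaystyle\hocolim_{S\ne\emptyset}\D(A_S)&\longrightarrow&\D(A_\emptyset)\\[2mm]
 {\scriptstyle I}\big\downarrow&&\big\downarrow{\scriptstyle I}\\[2mm]
 \displaystyle\hocolim_{S\ne\emptyset}\Omega^*(E(A_S))&\longrightarrow&\Omega^*(\K_n).
\end{array}
\]
The left arrow is a quasi-isomorphism by Lemma \ref{local} (2). The bottom arrow is an isomorphism on
$H^j$ for $j\le r/2-1$ by Lemma \ref{convergence}.

By \eqref{MV}, the cone of the top arrow is equivalent to $\D(A_\emptyset)/\Sigma$. This quotient is
spanned by the graphs with a moving vertex in every hole. Such a graph has $p\ge r$ moving vertices
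and satisfies $2e\ge3q+p$. Since $n\ge4$, its degree is
\[
 (n-3)(e-q)+(2e-3q-p)\ \ge\ e-q\ \ge\ r/2 .
\]
So the top arrow is also an isomorphism on $H^j$ for $j\le r/2-1$, and therefore so is the right
arrow. By Lemma \ref{local} (1) the same is true of $I=I\circ\sd$ on $\D$. As $r$ is arbitrary, the
theorem follows.
\end{proof}

\subsection{Non-trivalent graph cocycles}\label{nontrivalent}

Now let $n=3$. We collect the facts about $\delta$ which are needed for Theorem \ref{three}. Let
$\bD$ be the quotient of $\fD$, or equivalently of $\D$, by the graphs with a decoration other than
$1$. On $\bD$ we have $\partial=\delta$.

\begin{lem}\label{bounds}
\begin{enumerate}
\item $H^{k,l}(\bD^{<r})=0$ if $2k>r-1+l$, and $H^{k,l}(\bD)=0$ if $l\ge k\ge1$.
\item $H^{k,l}(\fD^{<r})=0$ if $2k>r-1+3l/2$.
\item Filter $\fD$ by the number of dots. The $j$-th quotient has cohomology $H^{k-j,l}(\D)$ in
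bidegree $(k,l)$.
\end{enumerate}
\end{lem}

\begin{proof}
Filter by the number $p$ of interval vertices. The $p$-th quotient of $\bD$, respectively $\fD$, is
up to a shift the direct summand of $\G(p)$, respectively $\G(p)\otimes\widetilde\Lambda^{\otimes p}$,
spanned by the graphs with no vacant vertex. By Theorem \ref{KLV} its cohomology is spanned by
forests without free vertices, having some number $j$ of decorations $\eta\theta$ and no other
non-trivial decoration. For such a forest $2k=p+l+j$. Each vertex contributes to $l$ its valence plus
the degree of its decoration minus one, so $l\ge2j$. This gives (2). In $\bD$ we have $j=0$, and
$p\ge k+1$ when $k\ge1$. This gives (1).

For (3), note that $\D$ is the normalization of the simplicial cochain complex
$[p]\mapsto\G(p)\otimes\Lambda^{\otimes p}$. The degeneracies insert vacant vertices, the inner faces
merge consecutive vertices, and the outer faces delete a vacant end vertex or give zero. The
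associated graded complex of $\fD$ is the normalization of the levelwise tensor product of this
object with the bar construction of the exterior algebra on $\eta$. The normalized bar construction
has zero differential, and one generator $[\eta|\cdots|\eta]$ in each bidegree $(j,0)$. Apply the
Eilenberg--Zilber theorem.
\end{proof}

By Theorem \ref{KLV}, $H(\D)$ and $H(\bD)$ are the $E_2$-terms of Sinha's spectral sequences for long
knots and for long knots modulo immersions. We quote the following results.

\begin{enumerate}
\item[(a)] The map $H(\D)\to H(\bD)$ is injective, and
$H(\bD)\cong H(\D)\otimes\R[L]\otimes\bigwedge(c)$ as bigraded spaces, where $L$ and $c$ have
bidegrees $(1,0)$ and $(2,1)$ \cite{Turchin04,Turchin07}; see also \cite{LTV,Moriya}.
\item[(b)] $H(\bD)$ is a free graded commutative algebra, whose space of generators is the cohomology
of connected hairy graphs, dual to that of the complex $\mathrm{HGC}_{1,3}$ \cite{Turchin10,AT}. A
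hairy graph with $g$ loops and $h$ hairs has order $g+h-1$. Its defect is the sum of
$(\text{valence}-3)$ over its internal vertices.
\item[(c)] Hairy graph cohomology has no class of defect $2$ and order at most $5$. In defect $1$ and
order at most $2$ it is spanned by $c$. See the tables in \cite{KWZ,BrW}.
\item[(d)] Kontsevich's complex $\mathrm{GC}_3$ of graphs without hairs has a non-zero class with $7$
vertices and $12$ edges \cite{BM,BrW}. Attaching one hair in all possible ways embeds
$H(\mathrm{GC}_3)$ in $H(\mathrm{HGC}_{1,3})$; see \cite[\S1]{KWZ}.
\end{enumerate}
Statement (c) and the first half of (d) are computer calculations, which we take from these sources.

\begin{lem}\label{table}
We have $H^{k,1}(\D)=0$ for $k\le2$, and $H^{k,2}(\D)=H^{k,5}(\D)=0$ for $k\le5$. Moreover
$H^{6,4}(\D)\ne0$.
\end{lem}

\begin{proof}
By (a) and (b), $H(\D)$ has the bigraded dimensions of the free algebra on the hairy classes other
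than $L$ and $c$. By (c) the generators of defect $1$ have order at least $3$, and those of defect
$2$ have order at least $6$. This gives the claims for defects $1$ and $2$. The claim for defect $5$
follows from (a) and Lemma \ref{bounds} (1). The class in (d) has $6$ loops and defect $24-21=3$.
With one hair it has order $6$ and defect $4$.
\end{proof}

\section{Evaluation}

Throughout this section $n=3$, so the total degree of a graph is its defect. Theorem \ref{three} will
follow from the next statement.

\begin{thm}\label{nine}
$H_4(\fK)\subset F^9$.
\end{thm}

\begin{proof}
In Lemma \ref{low} below we show that
\begin{equation}\label{start}
 H_1(\fK)\subset F^5,\qquad H_2(\fK)\subset F^{10}.
\end{equation}

We first claim that every $z\in H_3(\fK)$ satisfies
\begin{equation}\label{claim}
 z\in F^9\quad\text{and}\quad\Delta_\lambda z\in F^9 .
\end{equation}
We use induction on the complexity, and treat the classes of Lemma \ref{generation} by means of Lemma
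\ref{operations}. Note that \eqref{claim} holds whenever $z\in F^{10}$.
\begin{itemize}
\item If $z=\Delta_\mu y$, then $z\in F^{10}$ by \eqref{start}.
\item If $z=\Delta_\lambda y$, then $z\in F^9$ by \eqref{start}, and $\Delta_\lambda z=0$.
\item If $z=\sigma_*(z_1\times\dots\times z_m)$ with at least two factors of positive degree, their
degrees are $(2,1)$ or $(1,1,1)$. So $z\in F^{15}$.
\item If only one factor $z_i$ has positive degree, we may take the others to be single knots, and
so assume $m=1$. By induction $z_1$ satisfies \eqref{claim}. Hence $z=\sigma_*z_1\in F^9$, and by
Lemma \ref{operations} (3),
\[
 \Delta_\lambda z\in w\,\sigma_*\Delta_\lambda z_1+F^9\subset F^9 .
\]
\end{itemize}
This proves \eqref{claim}.

Now let $z\in H_4(\fK)$, and use the same induction. If $z=\Delta_\mu y$ or $z=\Delta_\lambda y$, then
$z\in F^9$ by \eqref{claim}. Let $z=\sigma_*(z_1\times\dots\times z_m)$. A factor of degree $2$, $3$
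or $4$ lies in $F^9$, by \eqref{start}, by \eqref{claim} or by induction, and then $z\in F^9$.
Otherwise four factors have degree one, and $z\in F^{20}$.
\end{proof}

\begin{lem}\label{criterion}
Let $r\ge1$. A class $z\in H_*(\fK)$ lies in $F^r$ if and only if $\langle I(x),z\rangle=0$ for every
$\partial$-cocycle $x\in\fD^{<r}$.
\end{lem}

\begin{proof}
Fix a system of $r$ holes, and let $\Sigma\subset\fD(A_\emptyset)$ be as in \eqref{MV}. By \eqref{MV}
and Lemma \ref{local} (2), $I$ identifies $H(\Sigma,\partial)$ with the dual of the homology of
$\holim_{S\ne\emptyset}C_*(\widetilde E(A_S))$. So $z$ lifts to the total fiber exactly when it is
annihilated by the integrals of the cocycles in $\Sigma$.

A graph with fewer than $r$ moving vertices misses some hole. Hence
$\Sigma^{<r}=\fD(A_\emptyset)^{<r}$ and $\sd(\fD^{<r})\subset\Sigma$. This proves the ``only if''
part.

For the converse take a simple system. Each $A_S$ has fewer than $r$ bounded components. By Lemma
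\ref{local} and \eqref{MV}, both maps $\fD^{<r}\to\Sigma^{<r}\to\Sigma$ are quasi-isomorphisms. So
every cocycle in $\Sigma$ is cohomologous to $\sd(x)$ for a cocycle $x\in\fD^{<r}$.
\end{proof}

\begin{lem}\label{low}
$H_1(\fK)\subset F^5$ and $H_2(\fK)\subset F^{10}$.
\end{lem}

\begin{proof}
Let $(l,r)$ be $(1,5)$ or $(2,10)$. By Lemma \ref{criterion} it suffices to show that every
$\partial$-cocycle $x\in\fD^{<r}$ of degree $l$ is a $\partial$-coboundary in $\fD$. The component
$x_k$ of highest order is a $\delta$-cocycle. If $x_k=\delta y$, then $x-\partial y$ has lower order.
Applying this within $\fD^{<r}$, by Lemma \ref{bounds} (2), we may assume that $k\le2$ for $l=1$ and
$k\le6$ for $l=2$.

By Lemmas \ref{bounds} (3) and \ref{table}, $H^{k,1}(\fD)=0$ for $k\le2$ and $H^{k,2}(\fD)=0$ for
$k\le5$. So it remains only to show that $x_6$ is a $\delta$-coboundary in $\fD$ when $l=2$.

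The same two lemmas show that $H^{6,2}(\D)\to H^{6,2}(\fD)$ is surjective. Let $\Gamma\in\D^{6,2}$ be
a cocycle cohomologous to $x_6$. The image of $x_6$ in $\bD$ lies in $\bD^{<10}$, and
$H^{6,2}(\bD^{<10})=0$ by Lemma \ref{bounds} (1). So $\Gamma$ is a coboundary in $\bD$. By (a) of
\S\ref{nontrivalent} it is a coboundary in $\D$, and hence $x_6$ is one in $\fD$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{three}]
By Lemma \ref{table}, $H^{6,4}(\D)\ne0$. Let $\Gamma\in\D^{6,4}$ be a $\delta$-cocycle. Then
$\partial\Gamma$ has degree $5$ and order at most $5$. Since $\partial^2=0$, its component of highest
order is a $\delta$-cocycle, and by Lemma \ref{table} it equals $\delta y$ for some $y$ of the same
order. Replacing $\Gamma$ by $\Gamma-y$ and repeating, we reach a $\partial$-cocycle $\widehat\Gamma$.

Suppose $\widehat\Gamma$ is a $\partial$-coboundary. On $\bD$ the differential $\partial=\delta$
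preserves the order, so the image of $\Gamma$ in $\bD$ is a coboundary. Then $[\Gamma]=0$ by (a).

Finally, by \eqref{count} a graph of order at most $6$ and defect $4$ has at most $8$ interval
vertices. So any completion $\widehat\Gamma$ lies in $\fD^{<9}$. By Theorem \ref{nine} and Lemma
\ref{criterion}, $I(\widehat\Gamma)$ vanishes on $H_4(\fK)$. This group surjects onto $H_4(\K_3)$, so
$I(\widehat\Gamma)$ is exact.
\end{proof}

\begin{rem}
The vanishing does not depend on how the anomaly is treated. By Theorem \ref{nine} and the proof of
Lemma \ref{criterion}, every class in $H_4(\K_3)$ dies in $\holim_{S\ne\emptyset}C_*(E(A_S))$ for a
simple system of nine holes. This limit is the eighth stage of the homological Taylor tower. So no
non-zero class in $H^4(\K_3)$ comes from that stage. Yet $H^{6,4}(\D)$ is a non-zero term of
filtration eight in Sinha's spectral sequence, which degenerates over $\mathbb{Q}$ (see
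\cite{Moriya}). We do not compare these classes with those defined by Vassiliev's resolution of the
discriminant, and we do not decide whether $I$ is injective on $H^l(\D,\partial)$ for $l=1,2,3$.\qed
\end{rem}

\end{document}
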